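\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bprf}{\noindent{\it Proof.\ }}
\newcommand{\eprf}{\hspace*{\fill} \rule{1.6mm}{3.2mm} \vspace{1.6mm}}
\newcommand{\benu}{\begin{enumerate}\renewcommand{\labelenumi}{{\rm (\roman{enumi})}}\setlength{\itemsep}{0pt}}
\newcommand{\eenu}{\end{enumerate}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\Oi}{{\cal O}_\infty}
\newcommand{\sle}{\precsim_{\rm s}}
\newcommand{\nsle}{\not\precsim_{\rm s}}
\newcommand{\ip}[2]{\langle {#1},{#2}\rangle}
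\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cay}{Cay}

\begin{document}
\title{A simple nuclear $C^*$-algebra of real rank zero\\
with a finite and an infinite projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
{\footnotesize
We construct a unital simple separable nuclear $C^*$-algebra of real rank zero
which satisfies the UCT and is neither stably finite nor purely infinite.
Consequently, for every $n$ there is such an algebra whose $n\times n$ matrix
algebra is finite and whose $(n+1)\times(n+1)$ matrix algebra is infinite,
and $K$-theory does not classify the infinite simple nuclear $C^*$-algebras
of real rank zero.}
\end{abstract}

\section{Introduction}

Many natural classes of simple $C^*$-algebras split into a stably finite part
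and a purely infinite part.
T. Katsura proved a strong result of this kind in \cite{Ka}: a simple crossed
product of a Cuntz algebra by a quasi-free action of an abelian group is
AF-embeddable unless it is purely infinite.
One of the questions behind his work was whether every simple nuclear
$C^*$-algebra is stably finite or purely infinite.
This is true for unital algebras which absorb the Jiang--Su algebra \cite{GJS}.
In general it is false. Building on ideas of J. Villadsen \cite{V},
M. R\o rdam found a simple nuclear $C^*$-algebra with a finite and an infinite
projection \cite{R1}, and recently X. Ma and Y. Zheng found one which is not
purely infinite although all of its non-zero projections are infinite
\cite{MZ}.
Neither example has real rank zero. For the first this is shown in \cite{R2},
and the second has a projectionless hereditary subalgebra.
Real rank zero is the condition under which projections determine the
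comparison theory of an algebra, as they do for von Neumann algebras, and it is
the original setting of Elliott's classification program.
R\o rdam asked whether the dichotomy can fail for algebras of real rank zero,
and in particular for nuclear ones (\cite[Section 7]{R1}; see \cite{STW} for
related problems).

We answer this question in its nuclear form.
We construct a unital simple separable nuclear $C^*$-algebra $A$ of real rank
zero in the UCT class which has a non-zero finite projection and an infinite
one (Theorem \ref{main}).
As far as we know, no example which is both nuclear and of real rank zero has
been given before.

The algebra $A$ is generated by periodic band matrices over an inductive limit
$D$ of type I algebras.
We have to add many projections to $D$, periodically, without losing either
nuclearity or the failure of a certain Cuntz subequivalence.
Projections which are adjoined freely preserve this failure, but in general they
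destroy nuclearity.
Projections obtained by a dilation into finite dimensional representations
have the opposite defect.
Our main observation is that the two methods can be combined: it is enough that
the dilation imitates the free solution on a bounded number of vectors, and
perturbations of bounded rank do not lead out of the type I algebras.
A fixed point theorem finds the perturbation, and no characteristic classes
are used.

Several ingredients have older sources.
Forcing every section of a field of Hilbert spaces to vanish by a fixed point
theorem is an idea of J. Dixmier and A. Douady \cite{DD}.
The separation argument in Lemmas \ref{free1} and \ref{free2} is modelled on
the S-procedure of control theory (see \cite{MT}).
Finite dimensional representations are added to obtain simplicity as in
\cite{Go} and \cite{V}.
The passage from $D$ to $A$ follows the outline of \cite[Section 6]{R1}, and a
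similar use of band matrices appears in \cite{BR}.
The relation between almost commuting matrices and the cutting of band matrices
is familiar from \cite{H}; see \cite{AL} for a related result on real rank
zero.

Section \ref{PRE} collects the notation and the results which we quote.
In Section \ref{ENL} we study a single step of the construction.
These steps are arranged periodically in Section \ref{CON}, which gives the
algebra $D$.
In Section \ref{RR} we define $A$ and show that it is simple, nuclear and of
real rank zero.
The finite and the infinite projection are found in Section \ref{FIN}.

\section{Preliminaries}\label{PRE}

All $C^*$-algebras are separable. Representations of unital algebras are unital
and act on separable Hilbert spaces.
Matrices over a $C^*$-algebra $B$ may be rectangular, and a projection
{\it over} $B$ is a projection in some $\M_k(B)$.
We write $x^{(k)}$ for the direct sum of $k$ copies of $x$, and $1_k=1^{(k)}$.
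We write $x\precsim y$ if $x$ is a limit of matrices of the form $ayb$.
Recall that $x$, $x^*x$ and $xx^*$ are equivalent for this relation, and that
$x+y\precsim x\oplus y$.
Murray--von Neumann equivalence is denoted by $\sim$.
When $B$ is represented on $H$ we often omit the name of the representation,
and $pH$ denotes the range in $H^k$ of a projection $p\in\M_k(B)$.

\begin{definition}\rm
Let $p$ be a projection and $q$ a positive matrix over a unital $C^*$-algebra
$B$. We write $p\sle q$ if $p\oplus1_s\precsim q\oplus1_s$ for some $s$.
\end{definition}

We will treat this relation as a statement about linear equations.
Let $p\in\M_k(B)$ be a projection and $y=yp$ a matrix over $B$.
By a {\it solution} of $y\xi=0$ we mean a vector $\xi\in pH$ satisfying this
equation in some representation of $B$.
By the GNS construction, the vector states of the solutions of norm one are
exactly the states $\omega$ of $p\M_k(B)p$ with $\omega(y^*y)=0$.
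They form a weak$^*$ compact convex set, which is empty if and only if $y^*y$
is invertible in $p\M_k(B)p$.

\begin{lemma}\label{lin}
\benu
\item Suppose that $p\nsle q$, and let $h,h'$ be projections over $B$ with
$h\oplus1_n\sim h'\oplus1_n$ for some $n$. Then every equation of the form
$(q\oplus h')y\xi=0$ has a non-zero solution $\xi\in(p\oplus h)H$.
\item Suppose that $p\sle q$, and let $B_0$ be a dense $*$-subalgebra of $B$.
Then there are $s$, a matrix $y$ over $B_0$ and $\gamma>0$ such that
$\|(q\oplus1_s)y\xi\|\geq\gamma\|\xi\|$ for all $\xi\in(p\oplus1_s)H$ in all
representations.
\eenu
\end{lemma}

\bprf
If the equation in (i) has no non-zero solution, then
$p\oplus h\precsim q\oplus h'$. Adding $1_n$ and a complement of $h$ to both
sides gives $p\sle q$.
For (ii), write $p\oplus1_s=y^*(q\oplus1_s)y$ and perturb $y$.
\eprf

Let $z$ be a matrix of further operators.
A {\it polynomial} in $z$ is a matrix $y$ over the $*$-algebra generated by $B$
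and the entries of $z$.
It is a finite sum of products of copies of $z$ and $z^*$ with matrices over
$B$. Hence $y\xi$ is computed by a recursion
\begin{equation}\label{rec}
u_l=a_l\xi+\sum_{i<l}a_{li}w_i,\qquad w_l=z_lu_l\quad(l=1,\ldots,n),\qquad
y\xi=b\xi+\sum_{i=1}^nb_iw_i,
\end{equation}
where $z_l\in\{z,z^*\}$ and the coefficients are matrices over $B$.
If $z_l=z_lf$ for a projection $f$ over $B$, we may arrange that $u_l\in fH$.
Finitely many polynomials can be computed by one recursion.

We will use the following form of Kakutani's theorem.

\begin{theorem}[\cite{F}, \cite{Gl}]\label{kak}
Let $X$ be a non-empty compact convex subset of a Hausdorff locally convex
space. If $x\mapsto\Phi(x)$ assigns a non-empty convex subset of $X$ to each
$x\in X$ and has closed graph, then $x\in\Phi(x)$ for some $x\in X$.
\end{theorem}

A unital $C^*$-algebra has real rank zero if its invertible self-adjoint
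elements are dense among its self-adjoint elements.
Real rank zero passes to matrix algebras, hereditary subalgebras and inductive
limits \cite{BP}.
I. Kachkovskiy and Y. Safarov proved the following extension of results of
H. Lin \cite{L} and of P. Friis and M. R\o rdam \cite{FR}.
In a unital $C^*$-algebra $B$ of real rank zero, the distance from an element
$z$ to the normal elements with finite spectrum is at most a universal constant
times
$$\|z^*z-zz^*\|^{1/2}+\sup_{\lambda\in\C}\dist(z-\lambda,GL_0(B)),$$
where $GL_0(B)$ is the identity component of the invertible group
\cite[Theorem 1.1]{KS}.
If such a $B$ has cancellation of projections, then its invertible elements are
dense \cite[Section 6.5]{B1}, and therefore $GL(B)/GL_0(B)\cong K_1(B)$
\cite[V.3.1.26]{B2}.
Taking $z=a+ix$, we obtain the next statement.

\begin{theorem}\label{ks}
For every $\delta>0$ there is $\delta'>0$ with the following property.
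Let $B$ be a unital $C^*$-algebra with real rank zero, cancellation of
projections and $K_1(B)=0$. If $a,x\in B$ are self-adjoint and
$\|[a,x]\|<\delta'$, then there are commuting self-adjoint $a',x'\in B$ with
finite spectra such that $\|a-a'\|<\delta$ and $\|x-x'\|<\delta$.
\end{theorem}

\section{Stable comparison in enlarged algebras}\label{ENL}

In this section $B$ is a unital $C^*$-algebra, $p$ is a projection over $B$,
and $q$ is a positive matrix over $B$.

\begin{definition}\rm
Let $f$ be a projection over $B$ and let $r\geq1$.
Consider all pairs $(\pi,\kappa)$, where $\pi$ is a representation of $B$ on a
space $H$ and $\kappa$ is a self-adjoint contraction on $fH$ of rank at most
$r$. We denote by $B[f,r]$ the $C^*$-algebra generated by $B$ and the entries
of $\kappa$, with the supremum of the norms over all such pairs.
\end{definition}

\begin{lemma}\label{rank}
\benu
\item $B[f,r]$ is homotopy equivalent to $B$, and it is of type I if $B$ is.
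\item Let $\cC$ be a separating class of representations of $B$ which is closed
under finite direct sums. Then the pairs $(\pi,\kappa)$ with $\pi\in\cC$
separate $B[f,r]$.
\eenu
\end{lemma}

\bprf
(i) The homotopy is given by $\kappa\mapsto t\kappa$, $0\leq t\leq1$.
The hereditary subalgebra generated by $\kappa^2$ has a separating family of
representations of dimension at most $r$, so it is of type I.
It is Morita equivalent to the ideal generated by the entries of $\kappa$, and
the quotient by this ideal is $B$.

(ii) Take a pair $(\pi,\kappa)$, a polynomial $y\in B[f,r]$ and a unit vector
$\xi$. Write $\kappa=\sum_i\lambda_iv_iv_i^*$ with at most $r$ orthonormal
vectors $v_i$. The vector $(\xi,v_1,v_2,\ldots)$ defines a positive functional
on a matrix algebra over $B$, and $\|y\xi\|^2$ is a polynomial in finitely many
of its values. By the Hahn--Banach theorem this functional is a weak$^*$ limit
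of finite sums of vector functionals from $\cC$, and each such sum is given by
one vector $(\xi',v_1',v_2',\ldots)$ in a member of $\cC$.
For $\kappa'=\sum_i\lambda_i(fv_i')(fv_i')^*$, the numbers $\|\xi'\|$,
$\|\kappa'\|$ and $\|y(\kappa')\xi'\|$ tend to $1$, $\|\kappa\|$ and
$\|y(\kappa)\xi\|$. A slight rescaling makes $\kappa'$ a contraction.
\eprf

The next lemma says that an operator of rank $r$ can solve $r$ additional
equations.

\begin{lemma}\label{fix}
If $p\nsle q$ over $B$, then $p\nsle q\oplus(f-\kappa)^{(r)}$ over $B[f,r]$.
\end{lemma}

\bprf
Suppose not. By Lemma \ref{lin} (ii) there are $s$, $\gamma>0$ and polynomials
$y,y_1,\ldots,y_r$ in $\kappa$, with $y_i=fy_i$, such that
\begin{equation}\label{below}
\|(q\oplus1_s)y\xi\|+\sum_{i=1}^r\|(f-\kappa)y_i\xi\|\geq\gamma\|\xi\|
\qquad(\xi\in(p\oplus1_s)H)
\end{equation}
for every pair $(\pi,\kappa)$.
Compute these polynomials by one recursion (\ref{rec}).
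We introduce new unknowns $v_1,\ldots,v_r\in fH$ and regard them as an operator
$v:\C^r\to fH$.
For $c=(c_1,\ldots,c_n)\in(\C^r)^n$, replace the rule $w_l=\kappa u_l$ by
$w_l=vc_l$.
Then $u_l$, $y\xi$ and $y_i\xi$ turn into expressions $u_l(c)$, $y(c)$ and
$y_i(c)$ which are linear in $(\xi,v_1,\ldots,v_r)$, with coefficients over $B$
depending continuously on $c$. The expression $u_l(c)$ involves only
$c_1,\ldots,c_{l-1}$.
By Lemma \ref{lin} (i) with $h=h'=1_s\oplus f^{(r)}$, the system
$$(q\oplus1_s)y(c)=0,\qquad v_i=y_i(c)\quad(i=1,\ldots,r)$$
has a non-zero solution.
Let $S$ be the state space of the corner given by $p\oplus h$, and let
$Z(c)\subset S$ be the set of vector states of the solutions of norm one.
It is non-empty and convex, and $c\mapsto Z(c)$ has closed graph.

Fix $\delta>0$. For $\omega\in S$, given by a unit vector $(\xi,v)$, put
$$c_l'(\omega,c)=(\delta+v^*v)^{-1}v^*u_l(c)\in\C^r.$$
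The entries of $v^*v$ and $v^*u_l(c)$ are values of $\omega$, so $c_l'$ is a
well defined continuous function of $(\omega,c)$.
Its norm is bounded in terms of $\delta$ and of bounds for
$c_1,\ldots,c_{l-1}$.
Choosing radii successively, we find a product $X$ of closed balls such that
$c'$ maps $S\times X$ into $X$.
By Theorem \ref{kak}, the map
$(\omega,c)\mapsto Z(c)\times\{c'(\omega,c)\}$ has a fixed point.

Let $(\xi,v)$ be the corresponding solution, and put
$\kappa=v(\delta+v^*v)^{-1}v^*$.
This is a positive contraction of rank at most $r$, and $\kappa u_l(c)=vc_l$
for all $l$. Thus the modified recursion is the true one for this $\kappa$, and
we get $(q\oplus1_s)y\xi=0$ and $y_i\xi=v_i$.
In particular $1\leq(1+\sum_i\|y_i\|^2)\|\xi\|^2$, so $\|\xi\|$ has a positive
lower bound independent of $\delta$. On the other hand
$\|(f-\kappa)v\|=\|\delta v(\delta+v^*v)^{-1}\|\leq\delta^{1/2}$.
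For small $\delta$ this contradicts (\ref{below}).
\eprf

We now consider two free constructions. They are auxiliary, and the algebras
which they produce will not be part of our example.

\begin{lemma}\label{free1}
Let $f_1,f_2$ be non-zero projections over $B$ with
$f_1\oplus1_m\sim f_2\oplus1_m$ for some $m$.
Let $B'$ be the universal $C^*$-algebra generated by a unital image of $B$ and
the entries of a matrix $V$ with $V^*V=f_1$ and $VV^*=f_2$.
If $p\nsle q$ over $B$, then $p\nsle q$ over $B'$.
\end{lemma}

\bprf
Let $y$ be a polynomial in $V$, computed by (\ref{rec}).
By Lemma \ref{lin} (ii) it suffices to find a representation of $B'$ and a
non-zero $\xi\in(p\oplus1_s)H$ with $(q\oplus1_s)y\xi=0$.
Introduce unknowns $u_l'\in f_1H$ and $u_l''\in f_2H$.
Let $(u_l,w_l)$ stand for $(u_l',u_l'')$ if $z_l=V$, and for $(u_l'',u_l')$ if
$z_l=V^*$. We drop the rules $w_l=z_lu_l$, and keep the $n$ equations for the
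$u_l$ together with $(q\oplus1_s)(b\xi+\sum b_iw_i)=0$.
This is a linear system over $B$ in $(\xi,u',u'')$.
The Hermitian matrices
$$\big(\ip{u_i'}{u_j'}-\ip{u_i''}{u_j''}\big)_{i,j}$$
arising from its solutions of norm one form a compact convex set.

Suppose that this set does not contain $0$. Then there is a Hermitian
$\Lambda\in\M_n(\C)$, acting on the index $l$, such that
$\ip{\Lambda u'}{u'}-\ip{\Lambda u''}{u''}<0$ for every non-zero solution.
Let $\C^n=N_+\oplus N_-$, where $N_+$ and $N_-$ are the spectral subspaces of
$\Lambda$ for $[0,\infty)$ and $(-\infty,0)$.
Restrict the unknowns to $u'\in f_1H\otimes N_+$ and $u''\in f_2H\otimes N_-$.
Apart from $\xi$ and the last equation, there are now $n$ unknowns and $n$
equations, each lying in $f_1H$ or $f_2H$.
Lemma \ref{lin} (i) gives a non-zero solution, and for it
$\ip{\Lambda u'}{u'}-\ip{\Lambda u''}{u''}\geq0$. This is a contradiction.

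Hence there is a non-zero solution for which $u_l'\mapsto u_l''$ defines an
isometry between the linear spans. After adding infinitely many copies of a
faithful representation of $B$, we can extend it to a unitary
$V:f_1H\to f_2H$. Then all of (\ref{rec}) holds.
The vector $\xi$ is non-zero, because $\xi=0$ would force all $u_l$ and $w_l$
to vanish.
\eprf

\begin{lemma}\label{free2}
Let $f\in\M_k(B)$ be a projection, and let $a\in f\M_k(B)f$ be normal with
spectrum contained in a compact set $X$.
Let $Y\subset O\subset X$, with $Y$ closed and non-empty and $O$ open in $X$.
Let $\varphi:X\to[0,1]$ be a continuous function which takes only the values
$0$ and $1$ on $O\setminus Y$.
Let $B'$ be the $C^*$-algebra generated by $B$ and the entries of
$$R=P+\varphi(a)\chi_{X\setminus Y}(a),$$
with the supremum of the norms over all representations of $B$ and all
projections $P\leq\chi_Y(a)$ on $fH$.
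If $p\nsle q$ over $B$, then $p\nsle q$ over $B'$.
\end{lemma}

\bprf
We argue as in the previous proof, for a polynomial $y$ in $R$.
Functions on $X$ are understood to be evaluated at $a$.
Let $\theta(t)=\dist(t,Y)$, and let $\psi:X\to[0,1]$ be continuous, equal to
$1$ on $Y$ and to $0$ outside $O$.
Introduce unknowns $u_l',u_l''\in fH$, and put $u_l=u_l'+u_l''$ and $w_l=u_l'$.
Replace the rules $w_l=Ru_l$ by the equations
\begin{equation}\label{off}
\theta\,\big((1-\varphi)u_l'-\varphi u_l''\big)=0.
\end{equation}
The matrices $\big(\ip{\psi u_i''}{u_j'}\big)_{i,j}$ arising from the solutions
of norm one of the resulting system form a compact convex set.

If this set does not contain $0$, there is $\Lambda\in\M_n(\C)$ with
${\rm Re}\,\ip{\psi\Lambda u''}{u'}<0$ for every non-zero solution.
By compactness we may take $\Lambda$ invertible.
Since $GL_n(\C)$ is path connected, there is a continuous
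$\beta:X\to GL_n(\C)$ which equals $\Lambda^{-1}$ on $Y$ and $1$ outside $O$.
Substitute
$$u'=\varphi\eta,\qquad u''=\beta(1-\varphi)\eta,\qquad\eta\in(fH)^n.$$
Then (\ref{off}) holds automatically, because
$\theta\varphi(1-\varphi)(1-\beta)=0$ on $X$.
By Lemma \ref{lin} (i) the remaining equations have a non-zero solution
$(\xi,\eta)$, and $(\xi,u',u'')\neq0$ because $\eta=u'+\beta^{-1}u''$.
The function $\psi\varphi(1-\varphi)$ vanishes outside $Y$, so
$\ip{\psi\Lambda u''}{u'}=\ip{\psi\varphi(1-\varphi)\eta}{\eta}\geq0$.
This is a contradiction.

Take a non-zero solution with $\ip{\psi u_i''}{u_j'}=0$ for all $i,j$.
On the spectral subspace of $X\setminus Y$, equation (\ref{off}) says that
$u_l'=\varphi u_l$ and $u_l''=(1-\varphi)u_l$.
So this subspace contributes nothing to $\ip{\psi u_i''}{u_j'}$, and
$\chi_Yu_i''\perp\chi_Yu_j'$ for all $i,j$.
If $P$ is the projection onto the span of the vectors $\chi_Yu_j'$, then
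$Ru_l=u_l'$. Thus (\ref{rec}) holds, and $\xi\neq0$ as before.
\eprf

For a self-adjoint contraction $b$ in a corner with unit $f$, we put
$\Cay(b)=(f+ib)(f-ib)^{-1}$.
Every unitary of the corner with spectrum in the closed right half plane has
this form. The resolvent identity shows that
$\Cay(b)-\Cay(b')\precsim b-b'$.

\begin{corollary}\label{free3}
Suppose that $p\nsle q$ over $B$, and let $f\in\M_k(B)$ be a projection.
Each of the following can be achieved by a unital $*$-homomorphism $B\to B'$
such that $p\nsle q$ over $B'$.
\benu
\item For a given self-adjoint $x\in f\M_k(B)f$ and $\e>0$, there is a
self-adjoint unitary $V\in f\M_k(B')f$ with $V\phi(x)=(\sgn\cdot\phi)(x)$ for
all continuous $\phi$ which vanish on $[-\e,\e]$.
\item A given unitary $Z\in f\M_k(B)f$ equals $\Cay(b_1)\cdots\Cay(b_5)$ for
some self-adjoint contractions $b_i\in f\M_k(B')f$.
\eenu
\end{corollary}

\bprf
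(i) Apply Lemma \ref{free2} with $O=X$ a large interval, $Y=[-\e,\e]$, and
$\varphi$ equal to $0$ to the left of $Y$ and to $1$ to the right of $Y$.
Put $V=2R-f$.

(ii) Write the points of $X=\T$ as $e^{2\pi it}$. Let $Y$ and $O$ be given by
$|t-\frac12|\leq\frac1{20}$ and $|t-\frac12|<\frac14$.
Let $\varphi$ be $0$ for $\frac14\leq t\leq\frac9{20}$ and $1$ for
$\frac{11}{20}\leq t\leq\frac34$.
There is a continuous function $\phi$ on $\T$ which equals $t$ for
$|t|<\frac9{20}$ and $t-\varphi$ for $\frac14<t<\frac34$.
Put $b=\phi(Z)+\varphi(Z)-R$.
On the spectral subspace of $\T\setminus Y$ we have $\|b\|\leq\frac12$ and
$e^{2\pi ib}=Z$. On that of $Y$, the operator $b$ is within $\frac1{20}$ of
$\frac12-P$, so both $e^{2\pi ib}$ and $Z$ are within $\pi/10$ of $-1$.
Hence $\|b\|\leq1$ and $\|e^{2\pi ib}-Z\|<1$.
The five factors of $Z=(e^{\pi ib/2})^4(e^{-2\pi ib}Z)$ therefore have their
spectra in the closed right half plane.
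\eprf

Next we describe the step which is really used in the construction.
Let $e\in B$ be a projection, let $\sigma:B\to\M_d(\C)$ be a representation,
and let $k,r\geq1$. Put $C=B[e^{(k)},r]$.
Let $T\in\M_k(eCe)$ be a self-adjoint contraction, and put
$\Delta=e^{(k)}-T^2$.
We denote by $E=E(B,T,\sigma)$ the $C^*$-subalgebra of $\M_{1+kd}(C)$ which
consists of the block matrices $(x_{ij})_{i,j=0}^d$ with
$$x_{00}\in C,\qquad x_{i0},\,x_{0i}^*\in\overline{\Delta C^k},\qquad
x_{ij}\in C^*(e^{(k)},T)+\overline{\Delta\M_k(C)\Delta}\qquad(i,j\geq1).$$
Let $g\in E$ be the unit of $C$ placed at $(0,0)$, let $w_{ij}$ be $e^{(k)}$
placed at $(i,j)$, and put $\ell=w_{11}$.
Then $E$ is generated by $gEg=C$, the matrix units $w_{ij}$, the columns of
$\Delta^{1/2}$ placed at $(1,0)$, and $T$ placed at $(1,1)$.
There is a unital embedding
$$\iota:B\to E,\qquad\iota(b)=bg+\sum_{i,j=1}^d\sigma(b)_{ij}w_{ij}.$$
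We allow $d=0$, in which case $E=C$.

\begin{lemma}\label{res}
\benu
\item If $B$ is of type I and $K_1(B)=0$, then the same is true of $E$.
\item If $\rank\sigma(q)\leq K$ and $p\nsle q\oplus\Delta^{(K)}$ over $C$, then
$\iota(p)\nsle\iota(q)$ over $E$.
\eenu
\end{lemma}

\bprf
We may assume that $d\geq1$.
Let $J$ be the ideal of $E$ generated by $g$. It is Morita equivalent to $C$,
and $\ell J\ell=\overline{\Delta\M_k(C)\Delta}$.
Since $T^2$ is the unit modulo $\ell J\ell$, the algebra
$\ell E\ell/\ell J\ell$ is a quotient of $\C^2$, and $E/J$ is finite
dimensional. Now (i) follows from Lemma \ref{rank} (i).

Suppose that $\iota(p)\sle\iota(q)$.
Regard $p$ and $q$ as matrices over $gEg$. We have $p\leq\iota(p)$,
$\iota(q)\precsim q\oplus\ell^{(K)}$ and $1\sim g\oplus\ell^{(d)}$.
Hence $p'\oplus\ell^{(n)}\precsim q'\oplus\ell^{(n+K)}$ for some $n$, where
$p'=p\oplus g^{(s)}$ and $q'=q\oplus g^{(s)}$.
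So there are matrices $y_1=q'y_1'$ and $y_2=\ell^{(n+K)}y_2$ over $E$ such that
$y_1^*y_1+y_2^*y_2$ is an invertible element of the corner given by
$p'\oplus\ell^{(n)}$.
Modulo $J$ only the last $n$ columns of $y_2$ survive, and they form a left
invertible $(n+K)\times n$ matrix over $\ell E\ell/\ell J\ell$.
An invertible matrix over this finite dimensional algebra makes its last $K$
rows zero, and it lifts to an invertible matrix over $\ell E\ell$.
After multiplying $y_2$ by this lift, we may assume that the matrix $y_3$
formed by the last $K$ rows of $y_2$ has its entries in $J$.
Then $y_3y_3^*\in\M_K(\ell J\ell)$.

Now view everything as matrices over $C$. We have $y_3\precsim\Delta^{(K)}$,
and therefore
$$p'\oplus e^{(kn)}\precsim y_1\oplus y_2\precsim
q'\oplus e^{(kn)}\oplus\Delta^{(K)}.$$
Adding $(1-e)^{(kn)}$ to both sides, we get $p\sle q\oplus\Delta^{(K)}$ over
$C$.
\eprf

\begin{definition}\rm
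We call $T$ {\it $K$-harmless} if the following holds for every unital
inclusion $B\subset\widetilde B$: whenever $p\nsle q$ over $\widetilde B$, we
have $p\nsle q\oplus\Delta^{(K)}$ over $\widetilde B[e^{(k)},r]$.
\end{definition}

\begin{proposition}\label{step}
Let $B$, $e$, $\sigma$ and $K\geq1$ be given.
In each of the following cases there are $k$, $r$ and a $K$-harmless $T$ such
that the stated conclusion holds in $E=E(B,T,\sigma)$.
\benu
\item Let $b\in B$ and $\sigma(b)\neq0$. Then $\iota(e)$ lies in the ideal
generated by $\iota(b)$.
\item Let $f\in\M_n(eBe)$ be a projection and $x\in f\M_n(B)f$ self-adjoint,
and suppose that $\sigma(x)$ has an eigenvalue of modulus less than $\e$ on the
range of $\sigma(f)$. Then $\iota(x)$ is within $3\e$ of an invertible
self-adjoint element of $\iota(f)\M_n(E)\iota(f)$.
\item Let $f_1,f_2\in\M_n(eBe)$ be projections with
$f_1\oplus e^{(n)}\sim f_2\oplus e^{(n)}$ and $\sigma(f_1)\neq0$.
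Then $\iota(f_1)\sim\iota(f_2)$.
\eenu
\end{proposition}

\bprf
In (ii) and (iii) we will use the relation
\begin{equation}\label{cut}
b-\rho b\rho=(f-\rho)b+\rho b(f-\rho)\precsim(f-\rho)^{(2)},
\end{equation}
which holds for elements $b,\rho$ of a corner with unit $f$.

(i) Put $r=K$, $k=K+1$ and $T=\kappa$.
Since $\Delta\precsim e^{(k)}-\kappa$, Lemma \ref{fix} shows that $T$ is
$K$-harmless.
The ideal generated by $\iota(b)$ contains
$w_{1i}\iota(b)w_{j1}=\sigma(b)_{ij}\ell$. Hence it contains $\ell$, $1-g$ and
the entries of $\Delta$, regarded as elements of $gEg$.
For every pair $(\pi,\kappa)$, the positive operator $\sum_i(\kappa^2)_{ii}$ on
$eH$ has trace at most $r$. Thus $\sum_i\Delta_{ii}\geq(k-r)e=e$.
So the ideal contains $eg$, and with it $\iota(e)$.

(ii) Put $k=n$ and $r=4K$. Let $\phi$ be the odd function which is $0$ on
$[0,\e]$, is $1$ on $[2\e,\infty)$ and is linear in between. Put
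$$z=(f-|\phi|(x))^{1/2},\qquad T=\phi(x)+z\kappa z+(e^{(n)}-f).$$
This is a self-adjoint contraction which commutes with $f$, and
$\Delta=f-(fT)^2$.

Let $\zeta$ be a unit eigenvector as in the statement.
By means of the matrix units $w_{ij}$, the projection $\iota(f)$ splits into
three pieces. The first is $f$, placed in $\M_n(gEg)$. The second corresponds
to $\zeta$, and we identify it with $\ell$. The third corresponds to the
orthogonal complement of $\zeta$ in the range of $\sigma(f)$.
Let $U$ be
$$\begin{pmatrix}fT&\Delta^{1/2}\\ \Delta^{1/2}&-T\end{pmatrix}$$
on the first two pieces and $\sgn\sigma(x)$ on the third, with $\sgn0=1$.
Then $U$ is a self-adjoint unitary in $\iota(f)\M_n(E)\iota(f)$.
On the spectral subspaces where $|x|\geq2\e$ we have $z=0$, $T=\sgn x$ and
$\Delta=0$. Therefore $U$ commutes with $x_0=(|\iota(x)|-2\e)_+$, and
$\|Ux_0-\iota(x)\|\leq2\e$. The element $U(x_0+\e\iota(f))$ is as required.

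Let $p\nsle q$ over $\widetilde B$. Take $\widetilde B\to B'$ and $V$ from
Corollary \ref{free3} (i), and let $\rho$ be the generator of $B'[f,4K]$.
There is a $*$-homomorphism $\widetilde B[e^{(n)},r]\to B'[f,4K]$ which sends
$\kappa$ to $\rho V\rho$.
Since $V$ commutes with $z$ and $V|\phi|(x)=\phi(x)$, we have
$V=\phi(x)+zVz$. So, in the image,
$$V-fT=z(V-\rho V\rho)z,\qquad
\Delta=V(V-fT)+(V-fT)fT\precsim(f-\rho)^{(4)}$$
by (\ref{cut}). Lemma \ref{fix} gives $p\nsle q\oplus\Delta^{(K)}$ over
$B'[f,4K]$, and hence over $\widetilde B[e^{(n)},r]$.

(iii) Put $k=10n$, $r=200K$ and $f=f_2\oplus e^{(n)}$.
Choose $U$ over $B$ with $U^*U=f_1\oplus e^{(n)}$ and $UU^*=f$.
Let $\kappa_1,\ldots,\kappa_5$ be the five diagonal $2n\times2n$ blocks of
$\kappa$, each compressed by $f$. Write
$$U'=\Cay(\kappa_1)\cdots\Cay(\kappa_5)\,U
=\begin{pmatrix}u_{11}&u_{12}\\ u_{21}&e^{(n)}+u_{22}\end{pmatrix},$$
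and put
$$\Delta=\tfrac1{10}\big(u_{21}u_{21}^*+u_{12}^*u_{12}+u_{22}u_{22}^*
+u_{22}^*u_{22}\big)\oplus0,\qquad T=(e^{(k)}-\Delta)^{1/2}.$$
By the choice of $\Delta$, the partial isometry $U'\oplus e^{(k-n)}$ is a matrix
over $E$ when its second coordinate $e^{(k)}$ is identified with $\ell$.
Hence $f_1\oplus\ell\sim f_2\oplus\ell$ over $E$, where $f_1$ and $f_2$ are
placed in $\M_n(gEg)$.
The projections $\sigma(f_1)$ and $\sigma(f_2)$ have the same rank $m\geq1$,
and $\iota(f_i)\sim f_i\oplus\ell^{(m)}$. Thus $\iota(f_1)\sim\iota(f_2)$.

Let $p\nsle q$ over $\widetilde B$.
By Lemma \ref{free1} and Corollary \ref{free3} (ii), there is
$\widetilde B\to B'$ such that $p\nsle q$ over $B'$, and over $B'$ there are a
partial isometry $V$ from $f_1$ to $f_2$ and self-adjoint contractions $b_i$
with
$$(V\oplus e^{(n)})U^*=\Cay(b_1)\cdots\Cay(b_5).$$
Let $\rho$ be the generator of $B'[f,40K]$, and send $\kappa$ to
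$\diag(\rho b_1\rho,\ldots,\rho b_5\rho)$. This matrix has rank at most $r$ in
each of the defining representations, so we get a $*$-homomorphism.
By (\ref{cut}), in the image we have
$U'-(V\oplus e^{(n)})\precsim(f-\rho)^{(10)}$.
The matrices $u_{12}$, $u_{21}$ and $u_{22}$ are corners of this difference, so
$\Delta\precsim(f-\rho)^{(40)}$. We conclude by Lemma \ref{fix} as in (ii).
\eprf

\section{Construction of $D$}\label{CON}

We will apply each step of Proposition \ref{step} infinitely often, in a
periodic way, and the steps of different periods have to be interleaved.
We first set up a scheme for this, and choose its data afterwards.

An {\it event} is a pair $\nu=(j,n)$ with $j\geq0$ and $n\in\Z$, and $j$ is
called its {\it stage}. Each stage has three integers $L_j$, $m_j$ and $t_j$.
Here $L_0=1$ and $m_0=t_0=0$, each $L_{j+1}$ is a multiple of $L_j$ larger than
$L_j$, and
\begin{equation}\label{delay}
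t_j-m_j\geq t_i-m_i+L_i\qquad(i<j).
\end{equation}
The {\it level} and the {\it time} of $\nu$ are $m(\nu)=m_j+nL_j$ and
$t(\nu)=t_j+nL_j$. Events are ordered by time, and those with equal time by
stage. Let $S_\nu$ be the set of events which precede $\nu$ and have a lower
stage.

Each stage also has integers $k,r,d$. To an event $\nu$ we attach finitely many
{\it symbols}: the entries of a $k\times k$ matrix $\kappa_\nu$, of a
$d\times d$ matrix $w_\nu$ and of a $1\times k$ matrix $c_\nu$, and one more
symbol $\tau_\nu$.
For a set $F$ of events, let $\fA_F$ be the universal unital $C^*$-algebra
generated by an increasing family of projections $(e_m)_{m\in\Z}$ and by one
contraction for each symbol of each event in $F$.
Finally, each event $\nu$ comes with the following data.
\begin{itemize}\setlength{\itemsep}{0pt}
\item A finite set $G_\nu\subset S_\nu$, such that $G_\mu\subset G_\nu$ for all
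$\mu\in G_\nu$.
\item A self-adjoint contractive $k\times k$ matrix $T_\nu$ over the corner,
given by $e_{m(\nu)}$, of the $C^*$-algebra generated by $\fA_{G_\nu}$ and the
entries of $\kappa_\nu$.
\item A $d$-dimensional representation $\sigma_\nu$ of $\fA_{S_\nu}$. We regard
it as a representation of every $\fA_F$ by sending the symbols of all events
outside $S_\nu$ to $0$.
\end{itemize}
At stage $0$ we take $k=r=1$, $d=0$, $G_\nu=\emptyset$ and $T_\nu=0$.
For a multiple $L$ of $L_j$, the {\it shift} by $L$ sends $e_m$ to $e_{m+L}$
and an event $(i,n)$ with $i\leq j$ to $(i,n+L/L_i)$. It preserves the order.
We require that the data of $(j,n)$ are those of $(j,0)$ shifted by $nL_j$.

A set $F$ of events is {\it admissible} if its stages and its times are bounded
above and $G_\nu\subset F$ for all $\nu\in F$.
Such a set has only finitely many elements after any given time. If it is not
empty, it has a last element, whose removal leaves an admissible set.
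The sets $S_\nu$ and $G_\nu$ are admissible, and every finite set of events is
contained in a finite admissible set.

Let $F$ be admissible with last element $\nu$, and let $\pi$ be a
representation of $\fA_{F\setminus\{\nu\}}$ on a finite dimensional space $H$.
Put $M=(e_{m(\nu)}H)^k$, and let $\kappa$ be a self-adjoint contraction on $M$
of rank at most $r$. Let $T$ be the value of $T_\nu$ at $(\pi,\kappa)$.
We define a representation $\pi^{\nu,\kappa}$ of $\fA_F$ on
$H\oplus(M\otimes\C^d)$ as follows.
On $\fA_{F\setminus\{\nu\}}$ it is $\pi\oplus(1\otimes\sigma_\nu)$.
The matrix $\kappa_\nu$ goes to $\kappa$, whose entries act on $H$, and the
entries of $w_\nu$ go to the matrix units of $1\otimes\M_d(\C)$.
The row $c_\nu$ goes to $(1_M-T^2)^{1/2}$, regarded as a map from $H^k$ to the
first copy of $M$, and $\tau_\nu$ goes to $T$ acting on that copy.
If $d=0$, then $c_\nu$ and $\tau_\nu$ go to $0$.

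\begin{definition}\rm
The classes $\cC_F$ of finite dimensional representations of $\fA_F$, for
admissible $F$, are the smallest classes which are closed under unitary
equivalence and finite direct sums and satisfy the following.
\benu
\item $\cC_F$ contains the {\it trivial} representations. These are the ones in
which all symbols vanish, $e_{m(\nu)}=0$ for all $\nu\in F$, $e_m=0$ for all
sufficiently small $m$, and $e_m=1$ for all sufficiently large $m$.
\item If $\nu$ is the last element of $F$ and
$\pi\in\cC_{F\setminus\{\nu\}}$, then every $\pi^{\nu,\kappa}$ lies in $\cC_F$.
\eenu
\end{definition}

Our last requirement is that every event $\nu$ of stage $j$ satisfies
\begin{equation}\label{root}
\sigma_\nu\in\cC_{S_\nu},\qquad\sigma_\nu(e_{m(\nu)-L_j})=0.
\end{equation}
By induction, in each member of each $\cC_F$ we then have $e_m=0$ for small $m$
and $e_m=1$ for large $m$.
The class $\cC_F$ depends only on the stages up to the highest one in $F$.
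So the next two lemmas can be used when only finitely many stages have been
defined.

\begin{lemma}\label{class}
Let $F\subset F'$ be admissible.
\benu
\item Suppose that all stages in $F'\setminus F$ are higher than all stages in
$F$. If $\pi\in\cC_F$ and $\pi(e_{m(\mu)})=0$ for all $\mu\in F'\setminus F$,
then the extension of $\pi$ by zero lies in $\cC_{F'}$.
\item The restriction to $\fA_F$ of a member of $\cC_{F'}$ lies in $\cC_F$.
Moreover $\sigma_\nu|_{\fA_F}\in\cC_F$ whenever all events in $F$ precede
$\nu$.
\item Every member of $\cC_F$ is a direct summand of the restriction of a
member of $\cC_{F'}$.
\eenu
\end{lemma}

\bprf
We use induction on the number of operations which produce a member of a
class. Direct sums cause no difficulty. For $\nu\in F'$, let $F'_\nu$ be the
set of events in $F'$ which precede $\nu$.

(i) This is clear for trivial $\pi$. Let $\pi=\pi_0^{\nu,\kappa}$.
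By induction, the extension $\pi_0'$ of $\pi_0$ by zero lies in
$\cC_{F'_\nu}$. Since $\sigma_\nu$ vanishes on the symbols of higher stages,
$(\pi_0')^{\nu,\kappa}$ is an extension of $\pi$ by zero.
For each of the finitely many later events $\mu\in F'$ the space $M$ is zero,
so the operation $(\,\cdot\,)^{\mu,0}$ is again extension by zero.

(ii) Assume that the first statement is known for sets of stages lower than
$j$. We show the second statement for an event $\nu$ of stage at most $j$, say
of stage $i$. By (\ref{root}) and the assumption, $\sigma_\nu$ restricts to a
member of $\cC_{F\cap S_\nu}$.
Let $\mu\in F\setminus S_\nu$. If $\mu$ has stage $i$, then
$m(\mu)\leq m(\nu)-L_i$. If it has a higher stage, the same inequality follows
from $t(\mu)\leq t(\nu)$ and (\ref{delay}).
So $\sigma_\nu(e_{m(\mu)})=0$, and (i) gives $\sigma_\nu|_{\fA_F}\in\cC_F$.

Now we show the first statement for sets of stages at most $j$.
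Trivial representations restrict to trivial ones.
Consider $\pi^{\nu,\kappa}$, where $\nu$ is the last element of $F'$.
If $\nu\in F$, its restriction is obtained by applying
$(\,\cdot\,)^{\nu,\kappa}$ to the restriction of $\pi$.
Otherwise its restriction is the sum of $\pi|_{\fA_F}$ and a multiple of
$\sigma_\nu|_{\fA_F}$. In both cases it lies in $\cC_F$.

(iii) An operation $(\,\cdot\,)^{\mu,0}$ with $\mu\notin F$ only adds a direct
summand as far as the events of $F$ are concerned. Also
$(\pi_0\oplus\pi_1)^{\nu,\kappa\oplus0}\cong
\pi_0^{\nu,\kappa}\oplus\pi_1^{\nu,0}$ for arbitrary finite dimensional
$\pi_0,\pi_1$.
If $\pi$ is trivial, its projections $e_m$ define a trivial representation for
an initial segment of $F'$ with finite complement. Apply
$(\,\cdot\,)^{\mu,0}$ for the remaining $\mu\in F'$ in order.
If $\pi=\pi_0^{\nu,\kappa}$, induction gives $\pi_0'\in\cC_{F'_\nu}$ whose
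restriction contains $\pi_0$. Form $(\pi_0')^{\nu,\kappa\oplus0}$ and apply
$(\,\cdot\,)^{\mu,0}$ for the later $\mu\in F'$.
In both cases the result contains $\pi$.
\eprf

For a finite admissible set $F$, let $B_F$ be the quotient of $\fA_F$ by the
intersection of the kernels of the members of $\cC_F$.
By Lemma \ref{class} we have unital inclusions $B_F\subset B_{F'}$ for
$F\subset F'$. Let $B_\infty$ be the inductive limit of these algebras, and let
$B_j\subset B_\infty$ be the limit over the sets of stages at most $j$. Put
$$D=\overline{\bigcup_me_mB_\infty e_m},\qquad
D_j=\overline{\bigcup_me_mB_je_m}.$$
The shift by $L_j$ defines an automorphism $\alpha_j$ of $B_j$ and of $D_j$,
and $\alpha_{j+1}$ extends $\alpha_j^{L_{j+1}/L_j}$.
We have $0\neq e_m\neq e_{m+1}$, because this holds in $B_\emptyset$.

\begin{lemma}\label{struct}
\benu
\item If $F$ is a finite admissible set with last element $\nu$, then
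$B_F\cong E(B_{F\setminus\{\nu\}},T_\nu,\sigma_\nu)$, where $e=e_{m(\nu)}$, and
the inclusion of $B_{F\setminus\{\nu\}}$ corresponds to $\iota$.
\item Every $B_F$ is of type I, and $K_1(D)=0$.
\eenu
\end{lemma}

\bprf
(i) By Lemma \ref{class} (ii), $\sigma_\nu$ is a representation of
$B_{F\setminus\{\nu\}}$. Using $\iota$, and sending the symbols of $\nu$ to
the corresponding generators of $E$, we get a surjection $\fA_F\to E$.
The class $\cC_F$ consists of the direct sums of the representations
$\pi^{\nu,\kappa}$, since trivial representations are also of this form.
These representations come from the pairs $(\pi,\kappa)$ through the inclusion
$E\subset\M_{1+kd}(C)$, and they separate $E$ by Lemma \ref{rank} (ii).

(ii) The algebra $B_\emptyset$ is generated by commuting projections.
By (i) and Lemma \ref{res} (i), every $B_F$ is of type I and $K_1(B_F)=0$.
Thus $K_1(B_\infty)=0$. By (i), the symbols of $\nu$ lie in $e_mB_\infty e_m$ as
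soon as $m\geq m(\nu)$ and $\sigma_\nu(e_m)=1$.
So $B_\infty$ is the unitization of $D$.
\eprf

Put $q_n=e_n-\kappa_{(0,n)}$. This is a non-zero positive element of
$e_nD_0e_n$, and $\alpha_0(q_n)=q_{n+1}$.

\begin{proposition}\label{D}
The data can be chosen so that the following hold.
\benu
\item $D$ is simple, and it has real rank zero and cancellation of projections.
\item Let $f\in\M_n(D_l)$ be a projection, $x\in f\M_n(D_l)f$ self-adjoint and
$\e>0$. Then there is $j>l$ such that
$\bigoplus_{0\leq i<L_j/L_l}\alpha_l^{-i}(x)$ is within $\e$ of an invertible
self-adjoint element in the corner of matrices over $D_j$ given by
$\bigoplus_{0\leq i<L_j/L_l}\alpha_l^{-i}(f)$.
\item For no $N$ do we have $e_0\precsim\bigoplus_{|n|\leq N}q_n$ over $D$.
\eenu
\end{proposition}

\bprf
For each finite admissible set $F$, each $m\in\Z$ and each $n\geq1$ we list
countably many tasks.
\begin{itemize}\setlength{\itemsep}{0pt}
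\item[(a)] The non-zero elements $b=(b_0-\frac12)_+$, where $b_0$ runs through
a countable dense set of positive elements of $B_F$.
\item[(b)] The triples $(f,x,\e)$ such that $x$ is not invertible in
$f\M_n(B_F)f$. Here $\e>0$ is rational, and $(f,x)$ runs through a countable
dense set of the pairs formed by a projection $f\in\M_n(e_mB_Fe_m)$ and a
self-adjoint element $x=fxf$.
\item[(b$'$)] The same triples, together with an integer $l\geq0$ which bounds
the stages in $F$.
\item[(c)] The pairs of non-zero projections $f_1,f_2\in\M_n(e_mB_Fe_m)$ with
$f_1\oplus e_m^{(n)}\sim f_2\oplus e_m^{(n)}$ over $B_F$, one for each pair of
equivalence classes.
\end{itemize}
We define the stages $j=1,2,\ldots$ in turn, and treat one task at each.
By the usual diagonal enumeration, every task is treated at some stage $j$
which is higher than the stages in its set $F$, and higher than $l$ in case
(b$'$).

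Let a task be given at stage $j$, and write $\nu=(j,0)$.
Put $m_j=m$. Choose $t_j$ so large that (\ref{delay}) holds and
$F\subset S_\nu$.
Since $\cC_F$ separates $B_F$, there is $\pi\in\cC_F$ such that $\pi(b)\neq0$
in case (a), $\pi(x)$ has an eigenvalue of modulus less than $\e$ on the range
of $\pi(f)$ in cases (b) and (b$'$), and $\pi(f_1)\neq0$ in case (c).
By Lemma \ref{class} (iii) there is $\sigma_\nu\in\cC_{S_\nu}$ whose restriction
contains $\pi$. Now choose $L_j$ so large that (\ref{root}) holds.

In cases (a), (b) and (c), put $G_\nu=F$.
In case (b$'$), replace $f$ and $x$ by the direct sums which appear in (ii), and
let $G_\nu$ be the union of the corresponding shifts of $F$.
These shifts go backwards, so $G_\nu\subset S_\nu$, and the new $f$ is still a
matrix over $e_mB_{G_\nu}e_m$. The new $\sigma_\nu(x)$ still has a small
eigenvalue. The number
$$K_j=1+\sum_{i\leq t_j}\rank\sigma_\nu(e_i)$$
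is finite. Apply Proposition \ref{step} to $B_{G_\nu}$, $e_m$, $\sigma_\nu$ and
$K_j$. This gives $k$, $r$ and a $K_j$-harmless $T$, and we let $T_\nu$ be a
self-adjoint contractive lift of $T$. The other events of stage $j$ are defined
by shifting. By Lemma \ref{struct} (i), the conclusion of
Proposition \ref{step} holds in $B_{G_\nu\cup\{\nu\}}\subset B_j$.

A non-zero ideal of $D$ is an ideal of $B_\infty$, so it meets some $B_F$
non-trivially. Then it contains an element $b$ as in (a), and for each $m$ such
an element occurs in a task. So the ideal contains every $e_m$, and $D$ is
simple.
The tasks (b) show that every $e_mDe_m$ has real rank zero, and hence so has
$D$. The tasks (b$'$) give (ii) for a dense set of pairs $(f,x)$, the case of
invertible $x$ being obvious. They give it for all pairs, because close
projections are conjugate by a unitary close to $1$.
Suppose that $f_1\oplus h\sim f_2\oplus h$ over $D$. Up to equivalence we may
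assume that $f_1,f_2\in\M_n(e_mB_Fe_m)$ and
$f_1\oplus e_m^{(n)}\sim f_2\oplus e_m^{(n)}$ over some $B_F$.
If one of $f_1,f_2$ is zero, so is the other, as we see by counting ranks in the
members of $\cC_F$. Otherwise a task (c) gives $f_1\sim f_2$.
This proves (i) and (ii).

For a finite admissible set $F$, put $q_F=\bigoplus_{(0,n)\in F}q_n$, the empty
sum being $0$. We show by induction on the size of $F$ that $e_0\nsle q_F$ over
$B_F$. For $F=\emptyset$ this holds because $e_0\neq0$ and $B_\emptyset$ is
commutative. Let $\nu$ be the last element of $F$, and put
$F_0=F\setminus\{\nu\}$.
If $\nu=(0,n)$, then $B_F=B_{F_0}[e_n,1]$ and
$q_F=q_{F_0}\oplus(e_n-\kappa)$, so Lemma \ref{fix} applies.
Let $\nu$ have stage $j\geq1$. Then $q_F=\iota(q_{F_0})$.
Every $(0,n)\in F_0$ has $n\leq t(\nu)$, so
$\rank\sigma_\nu(q_{F_0})\leq K_j$.
Since $T_\nu$ is $K_j$-harmless and $B_{G_\nu}\subset B_{F_0}$,
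Lemma \ref{res} (ii) applies. This completes the induction.

A subequivalence as in (iii) would hold over some $B_F$, because $e_0$ is a
projection. We may assume that $F$ contains $(0,n)$ for $|n|\leq N$, and this
contradicts what we have just shown.
\eprf

\section{Simplicity and real rank of $A$}\label{RR}

We fix data as in Proposition \ref{D}, and a faithful representation of
$B_\infty$ on a space $H$.
Consider the matrices $a=(a_{mn})_{m,n\in\Z}$ such that
$$a_{mn}\in e_mD_je_n,\qquad a_{m+L_j,\,n+L_j}=\alpha_j(a_{mn}),$$
and such that, for some $w$, we have $a_{mn}=0$ whenever $|m-n|>w$.
We call them periodic band matrices, and $w$ a band width.
They form a unital $*$-algebra of bounded operators on $\bigoplus_ne_nH$.
Let $A_j$ be its closure. We have $A_j\subset A_{j+1}$, and we put
$$A=\overline{\bigcup_jA_j}.$$

\begin{proposition}\label{nuc}
The $C^*$-algebra $A$ is unital, separable and nuclear, and it satisfies the
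UCT.
\end{proposition}

\bprf
By Lemma \ref{struct}, $D_j$ is an inductive limit of type I algebras.
Grouping the indices into blocks of length $L_j$ and using the regular
representation, we identify $A_j$ with the corner of
$\M_{L_j}(D_j\rtimes_{\alpha_j}\Z)$ given by $\diag(e_1,\ldots,e_{L_j})$.
This corner is full, because the projections $\alpha_j^i(e_1)$ form an
approximate unit of $D_j$.
The class of separable nuclear $C^*$-algebras with the UCT contains those of
type I, and it is closed under inductive limits, crossed products by $\Z$ and
Morita equivalence \cite{RS}.
\eprf

\begin{proposition}\label{simple}
The $C^*$-algebra $A$ is simple.
\end{proposition}

\bprf
A non-zero ideal $I$ contains a non-zero positive element $a$ of some $A_l$.
After scaling, $a$ has a diagonal entry $b=a_{nn}$ of norm one.
Choose a periodic band matrix $a'\in A_l$ with $\|a-a'\|<1/4$.
Since $D$ is simple, there is $j\geq l$ such that $(b-\frac12)_+$ is full in
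$e_nD_je_n$. We may assume that $L_j$ exceeds a band width of $a'$.

For $m\in\Z$, let $\theta_m:e_mD_je_m\to A_j$ be the $*$-homomorphism which
sends $x$ to the diagonal matrix with entry $\alpha_j^i(x)$ at the position
$m+iL_j$ and zero elsewhere.
Then $\theta_n(e_n)a'\theta_n(e_n)=\theta_n(a'_{nn})$, so
$\dist(\theta_n(b),I)<1/2$.
Hence $I$ contains $\theta_n((b-\frac12)_+)$, and therefore $\theta_n(e_n)$.
For $n-L_j<m\leq n$ we have $e_m\leq e_n$, and so
$\theta_m(e_m)\precsim\theta_n(e_n)$ in $A_j$.
These projections $\theta_m(e_m)$ add up to $1$. Thus $I=A$.
\eprf

\begin{proposition}\label{rr0}
The $C^*$-algebra $A$ has real rank zero.
\end{proposition}

\bprf
Let $a$ be a self-adjoint periodic band matrix of band width $w\geq1$, and let
$\e>0$. We first cut $a$ into finite blocks.
For $N>2w$, let $P$, $P_-$ and $P_+$ be the projections onto the sets of
positions $[1,N]$, $[1,w]$ and $[N-w+1,N]$.
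Let $D'$ be the corner of $\M_N(D)$ given by $P=\diag(e_1,\ldots,e_N)$.
By Proposition \ref{D} (i) and Lemma \ref{struct} (ii), $D'$ has real rank zero
and cancellation, and $K_1(D')=0$.

Put $x=\diag(x_1e_1,\ldots,x_Ne_N)$, where the numbers $x_n$ are $0$ for
$n\leq w$, are $1$ for $n>N-w$, and increase linearly in between.
Then $\|[PaP,x]\|\to0$ as $N\to\infty$.
Given $\delta>0$, for large $N$ Theorem \ref{ks} yields commuting self-adjoint
$a',x'\in D'$ with finite spectra which are within $\delta$ of $PaP$ and $x$.
The spectral projection $Q'$ of $x'$ for $(\frac12,\infty)$ satisfies
$$\|[Q',PaP]\|\leq2\delta,\qquad\|Q'P_-\|\leq2\delta,\qquad
\|(P-Q')P_+\|\leq2\delta,$$
because $xP_-=0$ and $xP_+=P_+$.
Compress $Q'$ by $P-P_--P_+$, perturb the result to a projection with entries
in some $D_l$, and add $P_+$.
If $\delta$ is small enough, we obtain a projection $Q\in\M_N(D_l)$ with
$$P_+\leq Q\leq P-P_-,\qquad\|[Q,PaP]\|<\e.$$
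Increasing $l$, we may assume that $a\in A_l$ and $L_l\geq N$.

Let $Q_0$ be the sum of $Q$ and the projection onto all positions larger than
$N$. Each non-zero entry of $a-PaP$ has both indices at most $w$ or both
indices larger than $N-w$. Hence $[Q_0,a]=[Q,PaP]$.
Let $Q_i$ be obtained from $Q_0$ by applying $\alpha_l^i$ to the entries and
moving them by $iL_l$ positions. The projections $Q_i$ decrease.
The operator $Q_ia(1-Q_i)+(1-Q_i)aQ_i$ has norm less than $\e$ and is supported
on the positions $[iL_l+1,iL_l+N]$, where every other $Q_{i'}$ is $0$ or $1$.
Subtracting all these operators from $a$, we get a self-adjoint $a_1\in A_l$
which commutes with every $Q_i$ and satisfies $\|a-a_1\|<\e$.

The projections $f_i=Q_i-Q_{i+1}$ are finite matrices over $D_l$. They are
mutually orthogonal with sum $1$, and up to the numbering of positions we have
$f_i=\alpha_l^i(f_0)$ and $f_ia_1=\alpha_l^i(f_0a_1)$.
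Apply Proposition \ref{D} (ii) to $f_0$ and $f_0a_1$.
We get $j>l$ such that, with $f=\sum_{0\leq i<L_j/L_l}f_{-i}$, the element
$fa_1$ is within $\e$ of an invertible self-adjoint element of the corner of
matrices over $D_j$ given by $f$.
Repeating this element with period $L_j$, we obtain an invertible self-adjoint
element of $A_j$ which is within $2\e$ of $a$.
\eprf

\section{Finite and infinite projections of $A$}\label{FIN}

The diagonal matrix $q=\diag(q_n)_{n\in\Z}$ is a non-zero positive element of
$A_0$.

\begin{lemma}\label{notbelow}
The unit of $A$ is infinite, and $1\not\precsim q$ in $A$.
\end{lemma}

\bprf
Let $S\in A_0$ have the entries $S_{n+1,n}=e_n$ and no others. Then $S^*S=1$,
and $SS^*\neq1$ because $e_n\neq e_{n+1}$.

If $1\precsim q$, there is a periodic band matrix $y$ with
$\|y^*qy-1\|<1$. Let $N$ be a band width of $y$. The entry at $(0,0)$ gives
$$\Big\|\sum_{|n|\leq N}y_{n0}^*q_ny_{n0}-e_0\Big\|<1.$$
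Thus $e_0\precsim\bigoplus_{|n|\leq N}q_n$ over $D$, contrary to
Proposition \ref{D} (iii).
\eprf

We have arrived at our main result.

\begin{theorem}\label{main}
There is a unital simple separable nuclear $C^*$-algebra of real rank zero
which satisfies the UCT and contains both a non-zero finite projection and an
infinite projection. In particular, it is neither stably finite nor purely
infinite.
\end{theorem}

\bprf
By Propositions \ref{nuc}, \ref{simple} and \ref{rr0} and Lemma \ref{notbelow},
it only remains to find a non-zero finite projection in $A$.
Since $A$ has real rank zero, $\overline{qAq}$ contains a non-zero projection
$p$. An infinite projection in a simple $C^*$-algebra is properly infinite, so
every projection is subequivalent to it (see \cite[Section 2]{R1}).
If $p$ were infinite, we would get $1\precsim p\precsim q$.
Hence $p$ is finite.
\eprf

\begin{corollary}\label{matrix}
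For every $n\geq1$ there is a unital simple separable nuclear $C^*$-algebra $A'$
of real rank zero with the UCT such that $\M_n(A')$ is finite and
$\M_{n+1}(A')$ is properly infinite.
\end{corollary}

\bprf
Let $p\in A$ be a non-zero finite projection. As $A$ is simple, unital,
infinite dimensional and of real rank zero, there is a non-zero projection
$p_0$ with $p_0^{(n^2)}\precsim p$.
Let $k$ be the least integer such that $p_0^{(k)}$ is infinite. It exists
because $p_0$ is full, and $k>n^2$.
For $m=\lceil k/(n+1)\rceil$ we have $nm<k\leq(n+1)m$.
Take for $A'$ the corner of $\M_m(A)$ given by $p_0^{(m)}$.
\eprf

\begin{corollary}\label{ell}
The $C^*$-algebras $A$ and $A\otimes\Oi$ are unital, simple, separable, nuclear
and infinite, have real rank zero and satisfy the UCT. They have isomorphic
Elliott invariants, but they are not isomorphic.
\end{corollary}

\bprf
The algebra $A\otimes\Oi$ is simple and purely infinite, so it has real rank
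zero \cite{Z} and is not isomorphic to $A$.
The unital inclusion $A\to A\otimes\Oi$ is an isomorphism on $K$-theory by the
K\"unneth theorem. Both algebras are properly infinite. Hence they have no
tracial states, and every element of their $K_0$-groups is positive \cite{C}.
\eprf

\begin{remark}\rm
The algebras in Corollary \ref{matrix} are finite, but they are not stably
finite, and so they are neither quasidiagonal nor AF-embeddable.
Thus the alternative between pure infiniteness and AF-embeddability found in
\cite{Ka} does not extend to the simple nuclear $C^*$-algebras of real rank
zero in the UCT class, even to the finite ones.
Our construction says nothing about the other question raised there, whether
stably finite nuclear $C^*$-algebras are AF-embeddable.
\end{remark}

\begin{thebibliography}{STW}

\bibitem[AL]{AL}
An, Q.; Liu, Z. {\it Complexity rank one implies real rank zero.}
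Preprint, arXiv:2608.12089.

\bibitem[B1]{B1}
Blackadar, B. {\it $K$-theory for operator algebras.} Second edition.
Cambridge University Press, 1998.

\bibitem[B2]{B2}
Blackadar, B. {\it Operator algebras.} Encyclopaedia of Mathematical Sciences,
{\bf 122}. Springer, 2006.

\bibitem[BR]{BR}
Blackadar, B.; R\o rdam, M. {\it On the OpenAI resolution of the quasitrace
problem for $C^*$-algebras.} Preprint, arXiv:2612.08292.

\bibitem[BP]{BP}
Brown, L. G.; Pedersen, G. K. {\it $C^*$-algebras of real rank zero.}
J. Funct. Anal. {\bf 99} (1991), 131--149.

\bibitem[C]{C}
Cuntz, J. {\it $K$-theory for certain $C^*$-algebras.}
Ann. of Math. (2) {\bf 113} (1981), 181--197.

\bibitem[DD]{DD}
Dixmier, J.; Douady, A. {\it Champs continus d'espaces hilbertiens et de
$C^*$-alg\`ebres.} Bull. Soc. Math. France {\bf 91} (1963), 227--284.

\bibitem[F]{F}
Fan, K. {\it Fixed-point and minimax theorems in locally convex topological
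linear spaces.} Proc. Nat. Acad. Sci. U.S.A. {\bf 38} (1952), 121--126.

\bibitem[FR]{FR}
Friis, P.; R\o rdam, M. {\it Almost commuting self-adjoint matrices --- a short
proof of Huaxin Lin's theorem.} J. Reine Angew. Math. {\bf 479} (1996),
121--131.

\bibitem[Gl]{Gl}
Glicksberg, I. L. {\it A further generalization of the Kakutani fixed point
theorem, with application to Nash equilibrium points.}
Proc. Amer. Math. Soc. {\bf 3} (1952), 170--174.

\bibitem[GJS]{GJS}
Gong, G.; Jiang, X.; Su, H. {\it Obstructions to ${\cal Z}$-stability for unital
simple $C^*$-algebras.} Canad. Math. Bull. {\bf 43} (2000), 418--426.

\bibitem[Go]{Go}
Goodearl, K. R. {\it Notes on a class of simple $C^*$-algebras with real rank
zero.} Publ. Mat. {\bf 36} (1992), 637--654.

\bibitem[H]{H}
Hastings, M. B. {\it Making almost commuting matrices commute.}
Comm. Math. Phys. {\bf 291} (2009), 321--345.

\bibitem[KS]{KS}
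Kachkovskiy, I.; Safarov, Y. {\it Distance to normal elements in $C^*$-algebras
of real rank zero.} J. Amer. Math. Soc. {\bf 29} (2016), 61--80.

\bibitem[Ka]{Ka}
Katsura, T. {\it AF-embeddability of crossed products of Cuntz algebras.}
J. Funct. Anal. {\bf 196} (2002), 427--442; arXiv:math/0110095.

\bibitem[L]{L}
Lin, H. {\it Almost commuting selfadjoint matrices and applications.}
Operator algebras and their applications, 193--233, Fields Inst. Commun.,
{\bf 13}, Amer. Math. Soc., 1997.

\bibitem[MZ]{MZ}
Ma, X.; Zheng, Y. {\it Infinite projections and failure of pure infiniteness in
simple nuclear $C^*$-algebras.} Preprint, arXiv:2611.21234.

\bibitem[MT]{MT}
Megretski, A.; Treil, S. {\it Power distribution inequalities in optimization
and robustness of uncertain systems.} J. Math. Systems Estim. Control {\bf 3}
(1993), 301--319.

\bibitem[R1]{R1}
R\o rdam, M. {\it A simple $C^*$-algebra with a finite and an infinite
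projection.} Acta Math. {\bf 191} (2003), 109--142.

\bibitem[R2]{R2}
R\o rdam, M. {\it The real rank of certain simple $C^*$-algebras.}
Advances in operator algebras and mathematical physics, Theta Ser. Adv. Math.,
{\bf 5}, Theta, Bucharest, 2005.

\bibitem[RS]{RS}
Rosenberg, J.; Schochet, C. {\it The K\"unneth theorem and the universal
coefficient theorem for Kasparov's generalized $K$-functor.}
Duke Math. J. {\bf 55} (1987), 431--474.

\bibitem[STW]{STW}
Schafhauser, C.; Tikuisis, A.; White, S. {\it Nuclear $C^*$-algebras: 99
problems.} Preprint, arXiv:2506.10902.

\bibitem[V]{V}
Villadsen, J. {\it Simple $C^*$-algebras with perforation.}
J. Funct. Anal. {\bf 154} (1998), 110--116.

\bibitem[Z]{Z}
Zhang, S. {\it A property of purely infinite simple $C^*$-algebras.}
Proc. Amer. Math. Soc. {\bf 109} (1990), 717--720.

\end{thebibliography}
\end{document}
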